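\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\res}{\restriction}
\newcommand{\Basdim}{\mathrm{asdim}_{\mathbf{B}}}
\newcommand{\asdim}{\mathrm{asdim}}

\begin{document}

\title[Borel asymptotic dimension and elementary amenable groups]{Borel asymptotic dimension of actions of elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conley, Jackson, Marks, Seward, and Tucker-Drob proved that free Borel actions of groups with certain normal series have finite Borel asymptotic dimension. They left open the cases of non-free actions and of arbitrary locally finite factors. We settle both. Every Borel action of a countable elementary amenable group has Borel asymptotic dimension at most the Hirsch length of the group, and equality holds for free actions. Free continuous actions on zero-dimensional spaces obey the same bound for dynamic asymptotic dimension. The main step is that, for an arbitrary Borel action, extending the acting group by $\Z$ raises the dimension by at most one. It follows that all Borel actions of elementary amenable groups of finite Hirsch length are hyperfinite. For non-free actions this was open even for the lamplighter group $\Z_2 \wr \Z$. We also obtain that box spaces of elementary amenable groups have asymptotic dimension at most the Hirsch length.
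\end{abstract}

\maketitle

\section{Introduction}

Let a countable group $G$ act in a Borel way on a standard Borel space $X$. For finite $A \subseteq G$, the \emph{$A$-components} of a set $U \subseteq X$ are the connected components of the graph on $U$ that joins $x$ to $ax$ for $a \in A$. The \emph{Borel asymptotic dimension} $\Basdim(G \acts X)$ is the least $d$ such that, for every finite $A$, one can cover $X$ by $d+1$ Borel sets whose $A$-components have uniformly bounded size. Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{CJMST} introduced this invariant and showed that its finiteness makes the orbit equivalence relation hyperfinite. Their motivation was Weiss' question \cite{W84}, which asks whether all Borel actions of countable amenable groups are hyperfinite. Positive answers were previously known for finitely generated groups of polynomial growth \cite{JKL02}, abelian groups \cite{GJ15}, and locally nilpotent groups \cite{SS}.

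The main theorem of that paper \cite[Thm.~1.3]{CJMST} gives finite dimension for \emph{free} actions of groups that have a normal series of a special kind. Each factor must be finite, a union of finite characteristic subgroups, or torsion-free abelian of finite rank. The top factor may also be $\Z_2 \wr \Z$ or have uniform local polynomial growth. At the end of \cite[\S 6]{CJMST} two improvements are proposed and left open: allowing arbitrary locally finite factors, and allowing non-free actions.

All of these groups are elementary amenable and have finite Hirsch length $h(G)$. Our main theorem makes both improvements, and it determines the dimension of every free action of an elementary amenable group.

\begin{thm} \label{intro:main}
Let $G$ be a countable elementary amenable group, with $h(G) \in \N \cup \{\infty\}$.
\begin{enumerate}
\item[(a)] Every Borel action $G \acts X$ satisfies $\Basdim(G \acts X) \leq h(G)$.
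\item[(b)] If the action is free and $X \neq \varnothing$, then $\Basdim(G \acts X) = \asdim(G) = h(G)$.
\item[(c)] Every free continuous action of $G$ on a locally compact, zero-dimensional, second countable Hausdorff space has dynamic asymptotic dimension at most $h(G)$. Equality holds if the space is compact and nonempty.
\end{enumerate}
\end{thm}

Dynamic asymptotic dimension is the topological counterpart of $\Basdim$ defined by Guentner, Willett, and Yu \cite{GWY17}. The upper bounds come from the following extension theorem. It assumes nothing about the normal subgroup, which need not be amenable, and nothing about stabilizers.

\begin{thm} \label{intro:ext}
Let $N \lhd G$ be countable groups with $G/N$ elementary amenable. Then every Borel action $G \acts X$ satisfies
\[ \Basdim(G \acts X) \leq \Basdim(N \acts X) + h(G/N). \]
\end{thm}

The essential case is $G/N = \Z$. The authors of \cite[\S 6]{CJMST} point out that they knew no property implying finite dimension which survives extensions by $\Z$, and for this reason their induction keeps track of the whole ambient group. Theorem \ref{intro:ext} shows that finite dimension is itself such a property. Pilgrim \cite{Pil} proved a Hurewicz theorem for dynamic asymptotic dimension and applied it to odometers. That theorem needs a map to a finite-dimensional action of the quotient, and a general action has no such map.

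Combining Theorem \ref{intro:main} with the union theorem of \cite{CJMST} answers Weiss' question for a new class of groups.

\begin{cor} \label{intro:hyp}
Let $G$ be a countable group whose finitely generated subgroups are elementary amenable of finite Hirsch length. Then every Borel action of $G$ has a hyperfinite orbit equivalence relation.
\end{cor}

For arbitrary actions, a positive answer was known for polycyclic groups and groups of local polynomial growth \cite{CJMST}. Bernshteyn and Yu \cite{BY25} then treated all Borel graphs of polynomial growth, and Greb\'ik, Marks, Rozho\v{n}, and Shinko \cite{GMRS} reached growth $\exp(O(r^\gamma))$ with $\gamma \approx 0.15$. The last paper records non-free actions of $\Z_2 \wr \Z$ as an open case. Corollary \ref{intro:hyp} covers that group and the Baumslag--Solitar groups $BS(1,n)$. It also covers the following groups, for which even free actions are beyond the normal series theorem in general:
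\begin{itemize}
\item all (locally finite)-by-polycyclic groups, for example $F \wr \Z^n$ with $F$ finite, Houghton's groups, and the amenable lacunary hyperbolic groups of \cite{OOS};
\item all countable amenable linear groups in positive characteristic.
\end{itemize}
The applications in \cite{CJMST} to F{\o}lner tilings and almost finiteness have meanwhile been extended to all amenable groups \cite{GL26,ET26}, so we do not discuss them.

Since Theorem \ref{intro:main}(a) allows stabilizers, it has content even when $X$ is countable.

\begin{cor} \label{intro:box}
Let $G$ be a countable elementary amenable group and let $(H_n)_{n \in \N}$ be any subgroups. Then the spaces $G/H_n$ have asymptotic dimension at most $h(G)$, uniformly in $n$. In particular, every box space of $G$ has asymptotic dimension at most $h(G)$.
\end{cor}

The statement about box spaces was claimed by Finn-Sell and Wu \cite{FSW}. Their proof has a gap, which is explained in \cite{Pil}, where special cases are recovered.

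Let us describe the argument for $G/N = \Z$. Away from a set of periodic points, nearby points have a well-defined height difference in $\Z$. We cut the $N$-orbits into finite pieces and color these pieces at random with many colors. Call a point bad if a nearby piece at a slightly different height has the same color as its own piece. The points that are not bad can be handled by a multi-scale construction in the spirit of \cite[\S 6]{CJMST}. The bad points may form infinite clusters, because we have no control on the size of the pieces. However, pieces at different heights receive independent colors, so a path of bad points is very unlikely to gain height quickly. On a set with no such steep paths, a shortest-path potential supplies a substitute for the random coloring. The starting points of steep paths are so rare that, after derandomization, they form a set of small growth, and this set can be cut up by ball carving.

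Several of these tools are borrowed. Counting connected sets of rare events is the shattering method of Beck \cite{B91} and Alon \cite{A91}. Following it by a network decomposition, and derandomizing one cluster at a time, are techniques from distributed computing \cite{FG17,GHK18}; see \cite{Ber23,BW} for their use in descriptive set theory. Ball carving goes back to \cite{AP90,LS93} and appears in Borel form in \cite{BY25,GMRS}.

We do not prove that all free actions of all amenable groups of finite asymptotic dimension have finite Borel asymptotic dimension, although we know of no such group outside Theorem \ref{intro:main}. Nor do we settle Weiss' question for groups of infinite Hirsch length such as $\Z \wr \Z$.

\subsection*{Outline}
Section \ref{sec:prelim} fixes conventions and states the results we quote. Section \ref{sec:finite} treats finite extensions and periodic points. Section \ref{sec:tools} contains the lemmas on derandomization and ball carving. The extension theorem for $\Z$ is proved in Section \ref{sec:Z}. Theorems \ref{intro:main} and \ref{intro:ext} are deduced in Section \ref{sec:ea}, and the corollaries in Section \ref{sec:hyp}.

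\section{Preliminaries} \label{sec:prelim}

A positive integer $n$ also denotes the set $\{0, \ldots, n-1\}$. Metrics may take the value $\infty$, and $\asdim$ without a subscript is the standard asymptotic dimension.

\subsection{Groups}
The elementary amenable groups form the smallest class that contains the finite and the abelian groups and is closed under subgroups, quotients, extensions, and directed unions. We use the following facts from \cite[Lem.~1.7 and Thm.~1.8]{Hil}. Hirsch length does not increase on passing to subgroups, it is additive in extensions, and $h(\Z) = 1$. Every infinite finitely generated elementary amenable group has a finite-index subgroup that maps onto $\Z$.

When $G$ is finitely generated we fix a word length $|\cdot|$. For $H \leq G$ we put $H[r] = \{g \in H : |g| \leq r\}$, always using the word length of $G$. We write $v(r) = |G[r]|$, so that $v(ab) \leq v(a)^b$ for positive integers $a, b$. An action $G \acts X$ has the metric $\rho(x,y) = \min\{|g| : gx = y\}$, with balls $B(x;r) = G[r]x$. An \emph{$r$-path of length $m$} is a sequence $x_0, \ldots, x_m$ with $\rho(x_a, x_{a+1}) \leq r$ for all $a < m$. The terms \emph{$r$-connected} and \emph{$r$-component} refer to $r$-paths inside the set in question.

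\subsection{Admissible constructions}
We treat two settings at once.
\begin{enumerate}
\item[(B)] $G \acts X$ is a Borel action on a standard Borel space. \emph{Admissible} sets are Borel sets.
\item[(C)] $G \acts X$ is a free continuous action on a zero-dimensional second countable Hausdorff space. \emph{Admissible} sets are clopen sets.
\end{enumerate}
A function with finitely many values is admissible if its fibers are. A map $s \colon X \to X$ is admissible if $s(x) = \gamma(x) x$ for an admissible $\gamma \colon X \to G$ with finitely many values.

Define $\dim(G \acts X)$ in the same way as $\Basdim(G \acts X)$, but using admissible sets. In setting (C) this is the \emph{strong dynamic asymptotic dimension} of \cite[\S 10]{CJMST}. Directly from the definition, $\dim(G \acts X)$ is the supremum of $\dim(H \acts X)$ over the finitely generated subgroups $H \leq G$.

Suppose for the rest of this section that $G$ is finitely generated. For admissible $Y \subseteq X$, let $\kappa_r(Y)$ be the least number of admissible sets that cover $Y$ and have $r$-components of uniformly bounded diameter. Then $\kappa_r$ is subadditive. We put $\dim(Y) = \sup_r \kappa_r(Y) - 1$, so that $\dim(X) = \dim(G \acts X)$.

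A \emph{local rule} computes a value at $x$ from the values of finitely many admissible functions at the points $gx$, $|g| \leq T$, and from the knowledge of which of these points coincide. Here $T$ is a constant. Anything defined by a local rule is admissible. For every $T$ there is an admissible finite coloring of $X$ in which distinct points at distance at most $T$ have distinct colors; see \cite[Prop.~4.6]{KST99} for (B) and the proof of \cite[Thm.~10.7]{CJMST} for (C). When we must choose among finitely many options concerning a set of bounded diameter, we name its points by such a coloring and take the first option in a fixed order. With this convention, every construction in Sections \ref{sec:finite}--\ref{sec:Z} that is claimed to be admissible is a finite sequence of local rules.

Let $N \lhd G$ and suppose that $\dim(N \acts X) \leq d < \infty$. An \emph{$N$-cover with parameters $(r,R)$}, where $R \geq r$, is a pair of admissible maps $i \colon X \to d+1$ and $s \colon X \to X$ such that
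\begin{enumerate}
\item[(N1)] $s(x) \in N[R]x$ for all $x$;
\item[(N2)] if $y \in N[r]x$ and $i(x) = i(y)$, then $s(x) = s(y)$.
\end{enumerate}
One exists for every $r$ and some $R$: partition $X$ into $d+1$ admissible sets with uniformly finite $N[r]$-components, and let $s$ select a point from each component. From (N2) we get
\begin{enumerate}
\item[(N3)] $s$ takes at most $d+1$ values on each set $N[r/2]x$.
\end{enumerate}

\subsection{Standard asymptotic dimension}
A metric space has \emph{$(r,R)$-dimension at most $n$} if it is a union of $n+1$ sets whose $r$-components have diameter at most $R$.

\begin{lem}[\cite{CJMST}] \label{lem:source}
Let $Y \subseteq X$ be admissible, with $Y = X$ in setting \textup{(C)}.
\begin{enumerate}
\item[(a)] Suppose that for every $r$ there is an admissible $s \colon X \to X$ taking at most $n+1$ values on $B(y;r)$ for each $y \in Y$. Then $\dim(Y) \leq n$.
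\item[(b)] If $\dim(Y) < \infty$, then $\dim(Y) = \asdim(Y,\rho)$.
\item[(c)] Let a metric space be the union of sets $X_0, \ldots, X_{m-1}$, where $X_j$ has $(15 r_j, r_{j+1})$-dimension at most $n$ and $r_{j+1} \geq 5 r_j$. Then it has $(r_0, 5r_m)$-dimension at most $n$.
\end{enumerate}
\end{lem}

Part (a) is \cite[Lem.~3.1]{CJMST}, whose proof is a local rule. Part (b) is \cite[Thm.~4.2 and Lem.~10.3]{CJMST}. Part (c) is \cite[Lem.~4.4]{CJMST} with measurability ignored. We also need two theorems from coarse geometry.\footnote{They are stated in the literature for metrics with finite values. The extended case follows, since by compactness a failure is witnessed by a sequence of finite subsets $K_n$, which can be taken invariant in (a). On $\bigsqcup_n K_n$, replace each infinite or undefined distance between a point of $K_n$ and a point of $K_m$ by $\max(T_n, T_m)$, where $T_n$ grows fast enough. The result is a proper metric space satisfying the same hypotheses.}

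\begin{thm} \label{thm:coarse}
Let $Y$ be a metric space whose balls of finite radius are finite.
\begin{enumerate}
\item[(a)] \textup{(Kasprowski \cite{Kas})} If a finite group $F$ acts on $Y$ by isometries, then $\asdim(Y/F) = \asdim(Y)$.
\item[(b)] \textup{(Hurewicz theorem \cite{BD06,BDLM})} Let $f \colon Y \to \Z$ be $1$-Lipschitz. Suppose that for each $m$ the sets $f^{-1}([a,a+m])$ have asymptotic dimension at most $d$, uniformly in $a \in \Z$. Then $\asdim(Y) \leq d+1$.
\end{enumerate}
\end{thm}

With $N$ and $d$ as above, call a map $\psi$ from a metric space $Y$ to $X$ an \emph{$N$-embedding} if for every $r$ there is $r'$ with the following two properties. If $y, y'$ are within distance $r$, then $\psi(y') \in N[r']\psi(y)$. If $\psi(y') \in N[r]\psi(y)$, then $y, y'$ are within distance $r'$. Pulling back $N$-covers along $\psi$ shows that $\asdim(Y) \leq d$, with bounds that depend on $\psi$ only through the function $r \mapsto r'$.

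\section{Finite extensions and periodic points} \label{sec:finite}

In this section $G$ is finitely generated, $N \lhd G$, and $\dim(N \acts X) \leq d < \infty$. For non-free actions, the metric that $G$ induces on an $N$-orbit can be much smaller than the one coming from $N$, even if $N$ has finite index. Theorem \ref{thm:coarse}(a) lets us get around this.

\begin{lem} \label{lem:fold}
Let $M \geq N$ be a normal subgroup of finite index in $G$. Let $Y \subseteq X$ be admissible, with $Y = X$ in setting \textup{(C)}. Suppose that for every $r$ there is $\phi(r)$ such that $M[r]y \subseteq N[\phi(r)]y$ for all $y \in Y$. Then $\dim(Y) \leq d$.
\end{lem}

\begin{proof}
Let $C$ be a transversal for $G/M$ and put $\ell = \max_{c \in C} |c|$. For $y \in Y$ we have
\[ B(y;r) \subseteq \bigcup_{c \in C} c\, M[r+\ell]\, y \subseteq \bigcup_{c \in C} N[\phi(r+\ell) + 2\ell]\, c y. \]
By (N3) and Lemma \ref{lem:source}(a), $\dim(Y) < |C|(d+1)$. By Lemma \ref{lem:source}(b) it remains to show that $\asdim(Y,\rho) \leq d$.

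Let $G$ act diagonally on $X \times G/M$, and give $\tilde{Y} = Y \times G/M$ the restriction of the resulting metric. The finite group $G/M$ acts isometrically on $\tilde{Y}$ by right multiplication in the second coordinate, and the quotient is $(Y,\rho)$. By Theorem \ref{thm:coarse}(a), it is enough to check that $\psi(y, cM) = c^{-1}y$, for $c \in C$, is an $N$-embedding.

Suppose that $(y', c'M) = g(y, cM)$ with $|g| \leq r$. Then $c c'^{-1} g \in M[r+2\ell]$, so $c c'^{-1} y' = f y$ for some $f \in N[\phi(r+2\ell)]$. Hence $c'^{-1} y' = (c^{-1} f c)\, c^{-1} y$, where $c^{-1} f c \in N[\phi(r+2\ell) + 2\ell]$. Conversely, if $c'^{-1} y' = f c^{-1} y$ with $f \in N[r]$, then $c' f c^{-1}$ has length at most $r + 2\ell$ and sends $(y,cM)$ to $(y',c'M)$.
\end{proof}

Taking $M = N$ and $Y = X$ gives the following.

\begin{cor} \label{cor:finite}
If $G/N$ is finite, then $\dim(G \acts X) \leq d$.
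\end{cor}

Now suppose that $N$ is the kernel of an epimorphism $\pi \colon G \to \Z$. We take as generators of $G$ an element $t$ with $\pi(t) = 1$ together with finitely many elements of $N$. Thus $|\pi(g)| \leq |g|$. For a positive integer $L$ define
\[ P_L = \{x \in X : gx = x \text{ for some } g \in G[L] \setminus N\}, \qquad X_L = X \setminus P_L. \]
These sets are admissible, and $P_L$ is empty when the action is free.

\begin{cor} \label{cor:periodic}
For every $L$ we have $\dim(P_L) \leq d$.
\end{cor}

\begin{proof}
We may assume that we are in setting (B). Let $M = \pi^{-1}(L!\,\Z)$. Given $y \in P_L$, pick $g_0 \in G[L] \setminus N$ fixing $y$. If $g \in M[r]$, then $j = \pi(g)/\pi(g_0)$ is an integer with $|j| \leq r$. So $gy = g g_0^{-j} y \in N[r + rL]y$, and Lemma \ref{lem:fold} applies.
\end{proof}

For $x \in X_L$ and $y \in B(x; L/2)$, all elements of $G[L/2]$ that send $x$ to $y$ have the same image under $\pi$. We denote it by $\eta(x,y)$ and call it the \emph{height} of $y$ over $x$. We have $|\eta(x,y)| \leq \rho(x,y)$, and
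\[ \eta(x,z) = \eta(x,y) + \eta(y,z) \quad \text{if } x, y \in X_L \text{ and } \rho(x,y) + \rho(y,z) \leq L/2. \]
Also $\eta(y,x) = -\eta(x,y)$ when both sides are defined. Finally,
\begin{equation} \label{eqn:height}
\eta(x,y) = a \quad \Longrightarrow \quad y \in N[\rho(x,y) + |a|]\, t^a x.
\end{equation}

\section{Derandomization and ball carving} \label{sec:tools}

The two lemmas here apply to any finitely generated $G$. A \emph{random coloring} $u \colon X \to k$ has independent uniform values. We only consider events that depend on finitely many of these values.

Suppose that for each $x \in X$ we are given a set $E_x$ of functions $B(x;T) \to k$. Call this family \emph{admissible} if $\{(u(gx))_{g \in G[T]} : u \in E_x\}$ is an admissible function of $x$. We also regard $E_x$ as the event that $u \res B(x;T) \in E_x$.

\begin{lem} \label{lem:derand}
Let $(E_x)_{x \in X}$ be an admissible family as above, with each $E_x$ of probability at most $\delta$. Suppose that some admissible $s \colon X \to X$ takes at most $n$ values on each ball of radius $T$, and that
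\[ \delta \cdot (e\, v(2T))^n < 1. \]
Then there is an admissible $u \colon X \to k$ for which no event $E_x$ occurs.
\end{lem}

\begin{proof}
Put $K = e\, v(2T)$. The fibers of $s$ have uniformly bounded diameter. So we can split them admissibly into finitely many batches such that no ball of radius $T$ meets two fibers from the same batch. We define $u$ on one batch at a time. At any moment, let $p_x$ be the conditional probability of $E_x$ given the values defined so far.

Consider a fiber $\Pi$ in the current batch, and color it at random. For each of the finitely many $x$ such that $B(x;T)$ meets $\Pi$, let $F_x$ be the event that the new value of $p_x$ is more than $K$ times the old one. By Markov's inequality, $F_x$ has probability at most $1/K$. It depends only on the colors in $\Pi \cap B(x;T)$, so it is independent of the family of all $F_y$ with $\rho(x,y) > 2T$. This leaves at most $v(2T) - 1$ other events. By the Lov\'asz Local Lemma \cite[Cor.~5.1.2]{AS}, some coloring of $\Pi$ avoids every $F_x$. Choose one. This can be done for all fibers in the batch at the same time, since each $p_x$ is affected by at most one of them.

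Each $p_x$ changes at most $n$ times. So at the end $p_x \leq \delta K^n < 1$. As $u$ is then defined everywhere, $p_x = 0$.
\end{proof}

For $Z \subseteq X$ and $x \in Z$, let $B_Z^r(x;j)$ be the set of endpoints of $r$-paths in $Z$ that start at $x$ and have length at most $j$.

\begin{lem} \label{lem:carve}
Let $R$ be a multiple of $8$ that is large enough that $(1 + R^{-3/4})^{R/8} \geq R^3$. If $Z \subseteq X$ is admissible and $|B_Z^r(x;R)| < R^3$ for all $x \in Z$, then $\kappa_r(Z) \leq 4$.
\end{lem}

\begin{proof}
Put $\epsilon = R^{-3/4}$ and $b = R/8$, and abbreviate $B_Z^r$ to $B_Z$. We show that every admissible $W \subseteq Z$ splits into admissible sets $U$ and $W'$ such that the $r$-components of $U$ are uniformly bounded and
\begin{equation} \label{eqn:carve}
|W' \cap B_Z(y;a)| \leq \epsilon\, |W \cap B_Z(y; a + 2b)| \quad \text{for all } y \in Z \text{ and } a \in \N.
\end{equation}
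Applying this four times, starting from $Z$, leaves a set $W_4$ that satisfies $|W_4 \cap \{y\}| \leq \epsilon^4 |B_Z(y;R)| < 1$ for every $y \in Z$. So $W_4$ is empty, and the lemma follows.

Fix an admissible finite coloring in which distinct points of the same color are more than $2br$ apart, and go through the colors in order. Let $V$ be the set of points of $W$ not yet placed in $U$ or $W'$. For each $x \in V$ of the current color, let $j < b$ be least such that
\[ |V \cap B_Z(x;j+1)| \leq (1+\epsilon)\, |V \cap B_Z(x;j)|. \]
Such a $j$ exists, since otherwise $|B_Z(x;b)| > (1+\epsilon)^b \geq R^3$. Place the \emph{piece} $V \cap B_Z(x;j)$ in $U$, and place its \emph{rim} $V \cap B_Z(x;j+1) \setminus B_Z(x;j)$ in $W'$. Different centers $x$ of the same color use disjoint balls.

In the end every point of $W$ has been placed. When a piece is formed, all remaining points within distance $r$ of it go to its rim. Hence each $r$-component of $U$ lies in a single piece. The pieces are disjoint, and each rim is at most $\epsilon$ times as large as its piece. If a rim meets $B_Z(y;a)$, then its piece lies in $B_Z(y; a+2b)$. This gives (\ref{eqn:carve}).
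\end{proof}

\section{Extensions by \texorpdfstring{$\Z$}{Z}} \label{sec:Z}

Throughout this section $G$ is finitely generated, $N$ is the kernel of an epimorphism $\pi \colon G \to \Z$, and $\dim(N \acts X) \leq d < \infty$. We keep the notation $t$, $P_L$, $X_L$, $\eta$ from Section \ref{sec:finite}.

\begin{thm} \label{thm:Z}
Under these assumptions, $\dim(G \acts X) \leq d+1$.
\end{thm}

Most of the work goes into bounding $\kappa_r(X)$ independently of $r$. The first lemma says that it is enough to distinguish nearby heights by a coloring. The number of colors affects the scale at which the coloring must work, but it does not affect the resulting bound. The use of one scale for each color follows \cite[Lems.~6.2 and 6.3]{CJMST}.

\begin{lem} \label{lem:plates}
For all positive integers $r$ and $k$ there are integers $r^*(r,k) \geq r$ and $L^*(r,k) \geq 2r^*(r,k)$ with the following property. Let $L \geq L^*(r,k)$, let $Y \subseteq X_L$ be admissible, and let $\lambda \colon Y \to k$ be admissible. Suppose that for all $x, y \in Y$,
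\begin{equation} \label{eqn:sep}
\rho(x,y) \leq r^*(r,k) \text{ and } 0 < |\eta(x,y)| \leq 3r \quad \Longrightarrow \quad \lambda(x) \neq \lambda(y).
\end{equation}
Then $\kappa_r(Y) \leq 7(d+1)$.
\end{lem}

\begin{proof}
Put $r_0 = 100r$. For $n \in k$ in turn, choose an $N$-cover $(i_n, s_n)$ with parameters $(r_n, R_n)$, and put $r_{n+1} = 100 R_n$. Let $r^*(r,k) = r_{k-1}$ and $L^*(r,k) = 1000 R_{k-1}$. Any two points compared below will be within distance $100 R_{k-1}$, so heights are defined and additive wherever we use them.

Fix $i \in d+1$ and let $Y_i = \{x \in Y : i_{\lambda(x)}(x) = i\}$. It suffices to prove that $\kappa_r(Y_i) \leq 7$. Call $\lambda(x)$ the \emph{rank} of $x$. A \emph{plate} of rank $n$ is a nonempty set of the form $\{x \in Y_i : \lambda(x) = n,\ s_n(x) = z\}$. The plates partition $Y_i$. Any two points in a plate of rank $n$ are related by an element of $N[2R_n]$, so we may speak of the height $\eta(P,P')$ of one plate over a nearby one. By (\ref{eqn:sep}), (\ref{eqn:height}), and (N2):
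\begin{enumerate}
\item[(P)] If $x, y \in Y_i$ both have rank $n$, and $\rho(x,y) \leq r_n$ and $|\eta(x,y)| \leq 3r$, then $x$ and $y$ lie in the same plate.
\end{enumerate}

We assign to each plate another plate, or itself, as its \emph{root}, working in decreasing order of rank. The root of a point is the root of its plate. Let $P$ have rank $n$. Call $y \in Y_i$ an \emph{anchor} for $P$ if $y$ has rank greater than $n$, $\rho(P,y) \leq r_n/2$, and the root $Q$ of $y$ satisfies $|\eta(P,Q)| \leq r$. If $P$ has an anchor, choose one and give $P$ the same root as that anchor. Otherwise $P$ is its own root. The \emph{cluster} of a root is the set of points having that root. Every point of a cluster has height at most $r$ in absolute value over the root.

Start at $x \in Y_i$ and pass repeatedly from a point to the chosen anchor of its plate. The ranks increase strictly, and the sequence ends in the root of $x$. A step taken from rank $l$ has length at most $2R_l + r_l/2 \leq 3R_l$. For $n$ at most the rank of the root of $x$, let $x^{(n)}$ be the first term that has rank at least $n$. Then
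\begin{equation} \label{eqn:drift}
\rho(x, x^{(n)}) \leq \sum_{l < n} 3R_l \leq r_n/25.
\end{equation}
If $n$ is the rank of the root, then $x^{(n)}$ lies in the root. In particular the clusters are uniformly bounded.

Say that two distinct roots are \emph{adjacent} if their clusters contain points $x$ and $x'$ with $\rho(x,x') \leq r$. Adjacent roots $P, P'$ satisfy $|\eta(P,P')| \leq 3r$. They cannot have the same rank $n$. Indeed, we would have $x^{(n)} \in P$ and $x'^{(n)} \in P'$ at distance at most $r + 2r_n/25 \leq r_n$, contrary to (P).

Now let $P$ be a root of rank $n$. Let $P' \neq P''$ be roots adjacent to $P$, of ranks $n'$ and $n''$ with $n < n' \leq n''$. We claim that $|\eta(P',P'')| > r$. Choose $x'$ and $x''$ in the clusters of $P'$ and $P''$, each within distance $r$ of the cluster of $P$. By (\ref{eqn:drift}),
\[ \rho(x',x'') \leq 2r + 2r_n/25 + 2R_n \leq 3R_n \leq 3r_{n'}/100. \]
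So the points $y' = x'^{(n')} \in P'$ and $y'' = x''^{(n')}$ are within distance $r_{n'}/2$. Suppose that $|\eta(P',P'')| \leq r$. If $y''$ has rank $n'$, then $|\eta(y',y'')| \leq 2r$, and (P) puts $y''$ in $P'$. This is impossible because the root of $y''$ is $P''$. If $y''$ has rank greater than $n'$, then it is an anchor for $P'$. This is impossible because $P'$ is a root. The claim follows.

Thus the roots adjacent to $P$ that have rank at least $n$ all have rank greater than $n$, and their heights over $P$ lie in $[-3r,3r]$ and differ pairwise by more than $r$. There are at most $6$ of them. Coloring greedily in decreasing order of rank, we can give the roots $7$ colors so that adjacent roots get different colors. Give each point of $Y_i$ the color of its root. Then every $r$-component of a color class lies in one cluster.
\end{proof}

The next lemma produces such a coloring on any set in which it is impossible to climb quickly. The \emph{rise} of a $q$-path $x_0, \ldots, x_m$ in $X_L$, where $L \geq 2q$, is $\sum_{a < m} \eta(x_a, x_{a+1})$. The path is \emph{steep} if its rise is at least $m/2$.

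\begin{lem} \label{lem:steep}
Let $q = r^*(r, 6r+2)$, let $L \geq L^*(r, 6r+2)$, and let $m \geq 1$. If $Y \subseteq X_L$ is admissible and contains no steep $q$-path of length $m$, then $\kappa_r(Y) \leq 7(d+1)$.
\end{lem}

\begin{proof}
Define the weight of a path to be twice its rise minus its length. Let $w(x)$ be the supremum of the weights of the $q$-paths in $Y$ that start at $x$. Paths of length $m$ in $Y$ have negative weight, so deleting the last $m$ steps of a path increases its weight. The supremum is therefore attained by a path of length less than $m$. Hence $w$ is given by a local rule and takes finitely many integer values.

Let $x, y \in Y$ with $\rho(x,y) \leq q$. Prefixing a step from $x$ to a path that starts at $y$ shows that $w(x) \geq w(y) + 2\eta(x,y) - 1$. The same holds with $x$ and $y$ exchanged, so
\[ |w(x) - w(y) - 2\eta(x,y)| \leq 1. \]
If $0 < |\eta(x,y)| \leq 3r$, this gives $1 \leq |w(x) - w(y)| \leq 6r+1$. So the reduction of $w$ modulo $6r+2$ satisfies (\ref{eqn:sep}) with $k = 6r+2$, and Lemma \ref{lem:plates} applies.
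\end{proof}

We now come to the probabilistic step. The order of the parameters matters. The scale $q$ of the paths is fixed before the number $k$ of colors, so $k$ can be chosen to beat the number of paths. The size of the colored pieces depends on $k$, and is absorbed afterwards by taking long paths.

\begin{prop} \label{prop:finite}
For every positive integer $r$ we have $\kappa_r(X) \leq 15(d+1) + 4$.
\end{prop}

\begin{proof}
Put $q = r^*(r, 6r+2)$, $\Delta = v(q)$, and $c = 2(q+6r)$. Choose $k$ so large that
\[ p := 6r(d+1)/k \leq \Delta^{-22c}. \]
Put $r^* = r^*(r,k)$, and take an $N$-cover $(i,s)$ with parameters $(2(r^*+3r), S)$. Choose $m \geq 1$ with $mq \geq r^* + S$, and put $\ell = 2mq$ and $D = v(5\ell) \leq \Delta^{10m}$. Finally, fix $L \geq \max\{2\ell,\ L^*(r,k),\ L^*(r,6r+2)\}$.

For $x \in X_L$ let
\[ V(x) = \{s(y) : y \in X_L,\ \rho(x,y) \leq r^*,\ 0 < |\eta(x,y)| \leq 3r\}. \]
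Given $u \colon X \to k$, call $x \in X_L$ \emph{bad} if $u(s(x)) \in u(V(x))$. Let $Z = Z(u)$ be the set of starting points of steep $q$-paths of length $m$ that consist of bad points. Whether $x \in Z$ depends only on $u \res B(x;\ell)$.

\medskip
\noindent \emph{Claim 1. For a random coloring $u$ and any $x$, the probability that $x \in Z$ is at most $\frac{1}{2} D^{-2}$.}

\smallskip
By (\ref{eqn:height}) and (N3), each of the $6r$ possible heights contributes at most $d+1$ points to $V(x)$. By (N1), the map $s$ preserves heights. So $s(x)$ has height $0$ over $x$, while the points of $V(x)$ have nonzero heights in $[-3r,3r]$. In particular $s(x) \notin V(x)$, and $x$ is bad with probability at most $p$.

Fix a steep $q$-path $x = x_0, \ldots, x_m$ in $X_L$, and put $\eta_a = \eta(x,x_a)$. Then $\eta_m \geq m/2$, and consecutive values of $\eta_a$ differ by at most $q$. Select the index $0$. After selecting $a$, select the first $a' > a$ with $\eta_{a'} > \eta_a + 6r$, if there is one. Consecutive selected heights differ by at most $6r + q$, and the last is at least $\eta_m - 6r$. So at least $m/c$ indices are selected.

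The event that $x_a$ is bad depends only on the colors of $V(x_a) \cup \{s(x_a)\}$. This set lies in $B(x;\ell)$, and its points have heights over $x$ in $[\eta_a - 3r, \eta_a + 3r]$. For the selected indices these intervals are disjoint, so the events are independent. Thus the whole path is bad with probability at most $p^{m/c} \leq \Delta^{-22m}$. There are at most $\Delta^m$ paths to consider, and $\Delta^{-21m} \leq \frac{1}{2} D^{-2}$. This proves Claim 1.

\medskip
\noindent \emph{Claim 2. For every sufficiently large $R$ there is an admissible $u$ such that $|B_Z^r(x;R)| < R^3$ for all $x \in Z = Z(u)$.}

\smallskip
Let $E_x$ be the event that $x \in Z$ and $|B_Z^r(x;R)| \geq R^3$. It depends only on $u \res B(x;T)$, where $T = rR + \ell$, and these events form an admissible family.

Suppose that $E_x$ occurs. Let $K$ be a maximal subset of $B_Z^r(x;R)$ that contains $x$ and has all pairwise distances greater than $2\ell$. By maximality $|K| \geq R^3/D$. Moreover $K$ is $5\ell$-connected, because $B_Z^r(x;R)$ is $r$-connected and $4\ell + r \leq 5\ell$. So $K$ has a $5\ell$-connected subset that contains $x$ and has exactly $\sigma = \lceil R^3/D \rceil$ points.

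Any $5\ell$-connected set of $\sigma$ points containing $x$ is traced by a $5\ell$-path of length $2(\sigma - 1)$ from $x$, which walks around a spanning tree. So $X$ contains at most $D^{2\sigma}$ such sets. If the points of such a set are pairwise more than $2\ell$ apart, then their memberships in $Z$ are independent. By Claim 1, the probability of $E_x$ is at most
\[ D^{2\sigma} \big(\tfrac{1}{2} D^{-2}\big)^{\sigma} \leq 2^{-R^3/D}. \]

On the other hand, $B(x;T) \subseteq \bigcup_{|a| \leq T} N[2T] t^a x$. So by (N3), an $N$-cover with first parameter $4T$ provides an admissible map that takes at most $n = (2T+1)(d+1)$ values on each ball of radius $T$. As $R \to \infty$ with the other parameters fixed, both $n$ and $\log v(2T)$ are $O(R)$. Therefore
\[ 2^{-R^3/D} (e\, v(2T))^n = 2^{-R^3/D + O(R^2)} < 1 \]
for large $R$, and Lemma \ref{lem:derand} proves Claim 2.

\medskip
Fix $R$ that satisfies both Claim 2 and the hypothesis of Lemma \ref{lem:carve}, and fix the corresponding $u$. Let $Y_0$ be the set of points of $X_L$ that are not bad, and let $Y_1$ be the set of bad points outside $Z$. Then
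\[ X = P_L \cup Y_0 \cup Y_1 \cup Z, \]
and all four sets are admissible. Corollary \ref{cor:periodic} gives $\kappa_r(P_L) \leq d+1$. On $Y_0$ the coloring $u \circ s$ satisfies (\ref{eqn:sep}), so $\kappa_r(Y_0) \leq 7(d+1)$ by Lemma \ref{lem:plates}. The set $Y_1$ contains no steep $q$-path of length $m$, so $\kappa_r(Y_1) \leq 7(d+1)$ by Lemma \ref{lem:steep}. Lastly, $\kappa_r(Z) \leq 4$ by Lemma \ref{lem:carve}.
\end{proof}

It remains to improve the bound to $d+1$. For free actions this is immediate from Lemma \ref{lem:source}(b) and the Hurewicz theorem. In general there is no global height function, so we adapt the local-to-global argument of \cite[Thm.~4.2]{CJMST}.

\begin{proof}[Proof of Theorem \ref{thm:Z}]
By Proposition \ref{prop:finite}, $n = \dim(X)$ is finite. By Lemma \ref{lem:source}(b) it suffices to prove that $\asdim(X,\rho) \leq d+1$.

Let $G$ act on $\hat{X} = X \times \Z$ by $g(x,j) = (gx, j + \pi(g))$. The projection to $\Z$ is $1$-Lipschitz. On $X \times [a, a+m]$ consider the map $\psi(x,j) = t^{a-j}x$. If $(y,j') = g(x,j)$, then $t^{a-j'} g t^{j-a}$ lies in $N[|g| + 2m]$ and sends $\psi(x,j)$ to $\psi(y,j')$. Conversely, if $f \in N$ sends $\psi(x,j)$ to $\psi(y,j')$, then $t^{j'-a} f t^{a-j}$ sends $(x,j)$ to $(y,j')$. So $\psi$ is an $N$-embedding, with bounds independent of $a$. Theorem \ref{thm:coarse}(b) now gives $\asdim(\hat{X}) \leq d+1$.

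Fix $r_0$. For $j = 0, \ldots, n$ choose $r_{j+1} \geq 5r_j$ such that $\hat{X}$ has $(15r_j, r_{j+1})$-dimension at most $d+1$. Cover $X$ by sets $U_0, \ldots, U_n$ whose $15r_n$-components have diameter at most some integer $T \geq 1$, and put $L = 4T$.

For $x \in X_L$, the map $y \mapsto (y, \eta(x,y))$ embeds $B(x;T)$ isometrically in $\hat{X}$. Indeed, suppose that $y = gx$ and $y' = g'x$ with $|g|, |g'| \leq T$, and let $f$ be a shortest element with $fy = y'$. Then $g'^{-1} f g \in G[L]$ fixes $x$, so $\pi(f) = \pi(g') - \pi(g)$.

Each $15r_n$-component of $U_j \setminus P_L$ lies in such a ball, and distinct components are more than $15r_j$ apart. Hence $U_j \setminus P_L$ has $(15r_j, r_{j+1})$-dimension at most $d+1$. By Corollary \ref{cor:periodic}, there is $r_{n+2} \geq 5r_{n+1}$ such that $P_L$ has $(15r_{n+1}, r_{n+2})$-dimension at most $d$. Applying Lemma \ref{lem:source}(c) to $U_0 \setminus P_L, \ldots, U_n \setminus P_L, P_L$ shows that $X$ has $(r_0, 5r_{n+2})$-dimension at most $d+1$.
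\end{proof}

\section{Elementary amenable groups} \label{sec:ea}

The next theorem holds in both settings. In setting (B) it is Theorem \ref{intro:ext}.

\begin{thm} \label{thm:ext}
Let $N \lhd G$ be countable groups with $G/N$ elementary amenable. Then $\dim(G \acts X) \leq \dim(N \acts X) + h(G/N)$.
\end{thm}

\begin{proof}
We may assume that $d = \dim(N \acts X)$ and $h = h(G/N)$ are finite, and we use induction on $h$. Let $H \leq G$ be finitely generated, and put $N_0 = H \cap N$ and $Q = H/N_0$. Then $\dim(N_0 \acts X) \leq d$, and $Q$ is elementary amenable with $h(Q) \leq h$. We must show that $\dim(H \acts X) \leq d + h$.

If $Q$ is finite, this follows from Corollary \ref{cor:finite}. Otherwise some finite-index subgroup of $Q$ maps onto $\Z$, and hence so does its normal core $Q_0$. In particular $h \geq 1$. Let $H_0 \lhd H$ be the preimage of $Q_0$, which is finitely generated, and let $K$ be the kernel of $H_0 \to Q_0 \to \Z$. Since $h(K/N_0) \leq h-1$, induction gives $\dim(K \acts X) \leq d + h - 1$. Theorem \ref{thm:Z} gives $\dim(H_0 \acts X) \leq d + h$, and Corollary \ref{cor:finite} gives the same bound for $H$.
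\end{proof}

For the equalities in Theorem \ref{intro:main} we need to know that $\asdim(G) = h(G)$. The inequality $\asdim(G) \leq h(G)$ is in \cite{DS06} for solvable groups and in \cite[Thm.~2.12]{FSW} in general. Equality is proved in \cite{DS06} for virtually polycyclic groups, and the general case is listed as a problem in \cite[\S 4.3]{EM}. It follows from a short averaging argument, related to those behind \cite{Sau06} and to the vanishing theorem of \cite{BDGW}. We include the argument without any claim of priority.

\begin{lem} \label{lem:hd}
If $G$ is a countable amenable group, then the homological dimension of $G$ over $\R$ is at most $\asdim(G)$.
\end{lem}

\begin{proof}
Suppose that $d = \asdim(G)$ is finite, and fix a proper left-invariant metric on $G$. Let $C_*$ be the oriented real chain complex of the full simplex with vertex set $G$. Each $C_n = \bigwedge^{n+1} \R G$ is a direct summand of the free module $(\R G)^{\otimes (n+1)}$. So $C_*$ is a projective resolution of $\R$ over $\R G$.

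Let $M$ be a right $\R G$-module, let $n > d$, and let $z \in M \otimes_{\R G} C_n$ be a cycle. It is a finite sum of terms $m \otimes \sigma$, in which the simplices $\sigma$ have diameter at most some $r$. Since $\asdim(G) = d$, there is a map $f \colon G \to G$ at bounded distance from the identity that takes at most $d+1$ values on each set of diameter at most $r$. For $g \in G$, the map $f^g(x) = g^{-1} f(gx)$ has the same properties with the same bounds. So the chain map $f^g_*$ vanishes on all $n$-simplices of diameter at most $r$.

For each chain $\gamma$, the function $g \mapsto f^g_* \gamma$ takes finitely many values. Let $F\gamma$ be its average under a right-invariant mean on $G$. Then $F$ is a chain map that preserves the augmentation. It is $G$-equivariant, because $f^g_*(a\gamma) = a f^{ga}_* \gamma$ for $a \in G$. Hence $F$ is chain homotopic to the identity over $\R G$. Since $(1 \otimes F) z = 0$, the cycle $z$ is a boundary.
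\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Theorem \ref{thm:ext} with $N$ trivial gives $\dim(G \acts X) \leq h(G)$ in both settings. This proves (a). It also proves the inequality in (c), since dynamic asymptotic dimension is at most the strong dynamic asymptotic dimension.

By a theorem of Kropholler and Mart\'inez-P\'erez \cite[Thm.~A]{KMP}, the homological dimension of an elementary amenable group over $\R$ is either infinite or equal to its Hirsch length. So Lemma \ref{lem:hd} gives $h(G) \leq \asdim(G)$. For a free action on a nonempty space, restricting covers to one orbit gives $\asdim(G) \leq \dim(G \acts X)$. Hence all three quantities agree, which proves (b). On compact spaces the dynamic asymptotic dimension equals its strong version \cite[Lem.~10.2]{CJMST}, and this completes the proof of (c).
\end{proof}

\section{Hyperfinite equivalence relations and box spaces} \label{sec:hyp}

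\begin{proof}[Proof of Corollary \ref{intro:hyp}]
Enumerate $G = \{g_0, g_1, \ldots\}$. Let $\rho_n$ be the metric on $X$ given by the action of $\langle g_0, \ldots, g_n \rangle$ with these generators. Then $\rho_0 \geq \rho_1 \geq \cdots$ are proper Borel metrics, and each has finite Borel asymptotic dimension by Theorem \ref{intro:main}(a). For such a sequence, \cite[Thm.~7.3]{CJMST} states that the union of the relations $\{(x,y) : \rho_n(x,y) < \infty\}$ is hyperfinite. This union is the orbit equivalence relation of $G$.
\end{proof}

\begin{cor}
Let $K$ be a field that has positive characteristic or is algebraic over $\Q$. Then every Borel action of a countable amenable subgroup of $GL_n(K)$ has a hyperfinite orbit equivalence relation.
\end{cor}

\begin{proof}
A finitely generated amenable subgroup of $GL_n(K)$ is virtually solvable by the Tits alternative. By the Lie--Kolchin--Mal'cev theorem, it has a finite-index subgroup $H$ that is triangular over a finitely generated field $K_0$, which we may take to be a number field in characteristic zero. The diagonal quotient of $H$ is finitely generated abelian. Its kernel has a finite series whose factors embed in the additive group of $K_0$, and such factors have finite $\Q$-rank. So $h(H) < \infty$, and Corollary \ref{intro:hyp} applies.
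\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:box}]
Apply Theorem \ref{intro:main}(a) to the action of $G$ on the countable set $\bigsqcup_n G/H_n$. The covers it provides, restricted to the orbits $G/H_n$, have bounds independent of $n$. The asymptotic dimension of a box space is the uniform asymptotic dimension of the finite quotients from which it is built.
\end{proof}

We close by noting the limits of the method. In Theorem \ref{thm:Z} the quotient $\Z$ is used to order heights and define the potential $w$, and its slow growth is used in Claim 2. We have no substitute for these steps when the quotient is an arbitrary amenable group of finite asymptotic dimension. For elementary amenable groups, Theorem \ref{intro:main}(b) shows that Corollary \ref{intro:hyp} is all that finite dimension of finitely generated subgroups can give for free actions. A positive answer to Weiss' question for $\Z \wr \Z$ will need a different criterion for hyperfiniteness.

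\end{document}
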